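\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,width=160mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{main}[theorem]{Main Result}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PG}{\mathsf{PG}}
\newcommand{\cV}{\mathcal{V}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title{Tight topological embeddings of the quaternionic and octonionic projective planes and their look-alikes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a tight topological embedding of a $2d$-manifold like a projective plane, spanning $\R^{3d+2}$, is either a Veronese variety or a triangulation on the $3d+3$ vertices of a simplex. This extends the theorem of Kuiper and Pohl on the real projective plane to all dimensions, in particular to the quaternionic and octonionic planes in $\R^{14}$ and $\R^{26}$. No regularity is assumed.
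\end{abstract}

\tableofcontents

\section{Introduction}
In \cite{KP}, Kuiper and Pohl determine the tight topological embeddings of the real projective plane that span $\R^5$. Although they assume nothing beyond continuity, only two sets occur up to projectivities: the Veronese surface and Banchoff's polyhedron on six vertices \cite{Ba}. In \cite{Ku}, Kuiper takes up the same problem for the $2d$-dimensional manifolds which are like projective planes \cite{EK}. Here the largest dimension that a tight embedding can span is $3d+2$. Among \emph{smooth} maps, the extremal ones are the Veronese embeddings. This is due to Kuiper for $d\leq 2$, and to Niebergall and Thorbergsson \cite{NT} for $d=4,8$, who use moving frames and computer algebra. \emph{Polyhedral} extremal examples were found by K\"uhnel \cite{KB} for $d=2$, by Brehm and K\"uhnel \cite{BK92} for $d=4$ and by Gaifullin \cite{Ga1} for $d=8$. We refer to \cite{BaK} for a survey.

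This leaves the question whether anything lies between the smooth and the polyhedral examples. To our knowledge, it has remained open in the quaternionic and octonionic dimensions. In the present paper we answer it, by an argument that is the same for all $d$.

\subsection{The main result}
In informal terms, our theorem is the following.
\begin{quote}\it
A topological manifold of dimension $2d$ with the mod $2$ homology of a projective plane, which is tight and spans $\R^{3d+2}$, is a Veronese variety or a subcomplex of a simplex.
\end{quote}
We do not assume that the manifold is homeomorphic to a projective plane, or even that it can be triangulated. The exact formulation is \textbf{Main Result~\ref{main}}.

\subsection{Motivation}
The dichotomy is least expected for $d=4,8$. In these dimensions there are infinitely many candidates for the manifold \cite{EK,Kr}. Moreover, the polyhedral examples can be modified by local moves, which for $d=8$ produce more than $10^{103}$ of them \cite{Ga1}. Our result says that they nevertheless admit no tight deformations other than projective ones.

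The method comes from incidence geometry. De Schepper and Van Maldeghem \cite{DV}, building on \cite{KSV}, characterise the Veronese varieties as point sets with a family of ovoids, such that two points lie on an ovoid and the spans of two ovoids meet in one point of the set. No axiom on tangent spaces is needed. Their key step is to project from the span of one ovoid and to show that the rest of the set maps bijectively onto an affine space \cite[Lemmas 7.1 and 7.2]{DV}. We carry this step over to tight sets, where there are no tangent spaces to begin with. The ovoids become Kuiper's top-cycles, which meet pairwise for homological reasons, and the projection from a top-cycle turns out to be bijective over an open convex set (Proposition~\ref{proj}).

Several other ingredients have a history. Lemmas~\ref{sections} and~\ref{blocks} are Kuiper's analysis of top-sets, and the projective plane formed by the top-cycles of a smooth embedding appears in \cite{Ku}. Lemma~\ref{radon} is a form of Radon inversion in the spirit of \cite{Sch}. The map $s$ of Section~\ref{projection} imitates the shorted operator of matrix theory \cite{An}. Convex bodies whose faces form a projective plane are studied in \cite{LNT}.

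\subsection{Structure of the paper}
\textbf{Section~\ref{defs}} contains the definitions and the two families of examples. In \textbf{Section~\ref{results}} we state the results and outline the proof, which occupies \textbf{Sections~\ref{basic}} to~\textbf{\ref{cases}}.

\begin{center}
\fbox{\parbox{0.9\textwidth}{All cohomology is \v Cech (equivalently, sheaf) cohomology with coefficients in $\Z_2$, for which we refer to \cite{Br}. Acyclic sets are non-empty.}}
\end{center}

\section{Tight sets and Veronese varieties}\label{defs}
\subsection{Definitions}
A compact set $M\subseteq\R^N$ is \emph{substantial} if it lies in no affine hyperplane. It is \emph{tight} if the restriction $H^*(M)\to H^*(M\cap\mathfrak h)$ is surjective for every closed half-space $\mathfrak h$. This is the dual form of Kuiper's definition by \v Cech homology.

\begin{defi}
A \emph{plane-like manifold} is a closed topological manifold $M$ of positive dimension whose mod $2$ Betti numbers add up to $3$.
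\end{defi}

By Poincar\'e duality, such a manifold is connected of even dimension $2d$, and $H^*(M)=\Z_2[\alpha]/(\alpha^3)$ with $\alpha$ of degree $d$. The manifolds like projective planes of Eells and Kuiper are plane-like.

\subsection{The examples}
Let $\A$ be one of $\R,\mathbb C,\mathbb H,\mathbb O$, and put $d=\dim_\R\A$. The \emph{Veronese variety} $\cV_2(\R,\A)\subseteq\PG(3d+2,\R)$ consists of the points
\[(x\overline x,y\overline y,z\overline z;\,y\overline z,z\overline x,x\overline y),\]
where $x,y,z\in\A$ and one of them equals $1$. In the affine space where the first three coordinates add up to $1$, it is a tight substantial copy of the projective plane over $\A$, see \cite{Tai}.

Secondly, a combinatorial $2d$-manifold with $3d+3$ vertices which is not a sphere is plane-like \cite{BK87}. It is tight when viewed as a subcomplex of the simplex in $\R^{3d+2}$, see \cite{AM} and \cite[Proposition 3]{BK92}.

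We will recognise the first family by means of the following theorem. An \emph{ovoid} of $\PG(d+1,\R)$ is a spanning set $O$ such that, for each $p\in O$, the lines meeting $O$ only in $p$ fill a hyperplane, and every other line through $p$ meets $O$ in exactly two points.

\begin{fact}[{\cite[Main Result 4.3]{DV}, over the reals}]\label{DVM}
Let $M$ be a spanning point set of $\PG(N,\R)$ and let $\Xi$ be a set of at least two $(d+1)$-spaces, each meeting $M$ in an ovoid. Suppose that
\begin{itemize}
\item[\emph{(MM1)}] any two points of $M$ lie in a member of $\Xi$;
\item[\emph{(MM2$^*$)}] any two distinct members of $\Xi$ intersect in exactly one point, which belongs to $M$.
\end{itemize}
Then $M$ is projectively equivalent to $\cV_2(\R,\A)$, where $\A\in\{\R,\mathbb C,\mathbb H,\mathbb O\}$ has dimension $d$.
\end{fact}

\section{Main results}\label{results}
\subsection{The precise statements}
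\begin{main}\label{main}
Let $M\subseteq\R^N$ be a tight substantial plane-like manifold of dimension $2d$, with $N\geq 3d+2$. Then $N=3d+2$ and one of the following holds.
\begin{itemize}
\item[$(i)$] We have $d\in\{1,2,4,8\}$, and $M$ is projectively equivalent to $\cV_2(\R,\A)$ with $\dim_\R\A=d$.
\item[$(ii)$] The convex hull of $M$ is a simplex, and $M$ is a subcomplex containing all its $3d+3$ vertices.
\end{itemize}
\end{main}

The bound on $N$ is Kuiper's; our argument yields it along the way.

\begin{cor}\label{finite}
Up to projectivities, there are only finitely many tight substantial plane-like $2d$-manifolds in $\R^{3d+2}$. In particular, of the infinitely many manifolds like projective planes in dimensions $8$ and $16$, only finitely many have a tight substantial topological embedding in $\R^{14}$ and $\R^{26}$, respectively.
\end{cor}

\begin{cor}\label{C1}
If $M$ as in Main Result~\ref{main} is a $C^1$-submanifold, or contains no line segment, then it is projectively equivalent to a Veronese variety.
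\end{cor}

\subsection{A note on the scope}
We treat embeddings only, whereas the smooth theorem of \cite{NT} also covers immersions. We do not enumerate the triangulations in $(ii)$. That is a finite problem, on which we refer to \cite{Ga1,Ga2}.

\subsection{Structure of the proof}
In \textbf{Section~\ref{basic}} we introduce the \emph{blocks}, the minimal faces of the convex hull that carry the class $\alpha$. In \textbf{Section~\ref{projection}} we project from a block, and deduce that $M$ is a union of faces and that blocks obey a modular law. \textbf{Section~\ref{exchange}} shows that a block and an extreme point outside it either generate the whole convex hull or have an exchange property. In \textbf{Section~\ref{cases}} these two alternatives lead to $(i)$ and $(ii)$, respectively.

\section{Basic properties of tight plane-like manifolds}\label{basic}
From now on, $M$ is as in Main Result~\ref{main}.

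\textbf{Notation.} We identify $\R^N$ with an affine hyperplane $\{e=1\}$ of $V=\R^{N+1}$. Let $X=\R_+M$, where $\R_+=[0,\infty)$, and let $C$ be the convex hull of $X$. This is a closed pointed cone spanning $V$. For a union of rays $A\subseteq C$ we put $[A]=A\cap\{e=1\}$. For a convex cone $A$ we write $\<A\>$ for its span, $\dim A$ for the dimension of $\<A\>$, $A^\circ$ and $\partial A$ for its relative interior and boundary, and $A^*\subseteq\<A\>^*$ for its dual cone.

Faces are faces of $C$, and a face is \emph{proper} if it differs from $C$. The smallest face containing $k\in C$ is $\Phi(k)$, and $\vee$ denotes the face generated, so $\Phi(k+k')=k\vee k'$. A non-zero vector $x$ is \emph{extreme} if $\Phi(x)=\R_+x$. All extreme vectors lie in $X$. A \emph{facet} of a face is a subface of codimension $1$. We write $E=P\oplus R$ if $E=P+R$ and $\<P\>\cap\<R\>=0$. Then $P$ and $R$ are \emph{summands} of $E$, and the faces of $E$ are the sums of a face of $P$ and a face of $R$.

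\begin{defi}
A compact subset of $M$ is \emph{essential} if $\alpha$ does not vanish on it. A face $E$ is \emph{essential} if $M\cap E$ is. A \emph{block} is a minimal essential face.
\end{defi}

\begin{lemma}\label{meet}
Any two essential sets intersect. A Hausdorff limit of essential sets is essential. In particular, if $E$ is a face, $h_n\to h$ in $E^*$ and all faces $E\cap\ker h_n$ are essential, then so is $E\cap\ker h$.
\end{lemma}
\begin{proof}
Two disjoint essential sets have disjoint open neighbourhoods, each carrying a cycle that represents the generator of $H_d(M;\Z_2)$. This is impossible, as the generator has self-intersection $1$. If $\alpha$ vanishes on a compact set, then it vanishes on a neighbourhood, by continuity of \v Cech cohomology. This gives the other assertions.
\end{proof}

\begin{lemma}\label{sections}
Let $E$ be a face, $u$ a linear form and $Y=M\cap E\cap\{u\geq0\}$. Then $H^*(M)\to H^*(Y)$ is surjective. Hence $Y$ is empty, or acyclic, or essential with the cohomology of $S^d$, or equal to $M$.
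\end{lemma}
\begin{proof}
For $E=C$ this is tightness. Suppose that the assertion holds for a face $E'$, and that $E=E'\cap\ker g$ with $g\geq0$ on $E'$. Then $Y$ is the intersection of the sets $M\cap E'\cap\{u-tg\geq0\}$, which decrease with $t$, so the assertion holds for $E$ by continuity. Every face is reached in finitely many such steps. Finally, $H^{2d}$ vanishes on every proper compact subset of $M$.
\end{proof}

\begin{lemma}\label{blocks}
Every inessential face lies in $X$. Every block $F$ has dimension $d+2$, and $[\partial F]$ is an essential subset of $M$.
\end{lemma}
\begin{proof}
Let $E$ be a face with $\partial E\subseteq X$ and $E\not\subseteq X$, and put $n=\dim E-1\geq1$. Then $M\cap E$ retracts onto the $(n-1)$-sphere $[\partial E]$, so it has non-zero reduced cohomology in degree $n-1$. Since $N>2d+1$, Lemma~\ref{sections} shows that $n=d+1$ and that $[\partial E]$ is essential. The first assertion follows by induction on the dimension. A convex subset of $M$ is inessential, so a block is not contained in $X$, and the above applies to it.
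\end{proof}

The next lemma computes linear sections of $M$ from its sections by half-spaces.

\begin{lemma}\label{radon}
Let $E$ be an essential face and let $a:V\to\R^n$, $n\geq1$, be a linear map vanishing on some non-zero vector of $E$. Put $Y=M\cap E$ and $Y_0=Y\cap\ker a$. For $u$ in the unit sphere $S\subseteq(\R^n)^*$, put $Y_u=Y\cap\{u\circ a\geq0\}$, and let $T=\{u\in S\mid Y_u\text{ is essential}\}$.
\begin{itemize}
\item[$(i)$] If $E\neq C$, $T$ is a closed hemisphere and $Y_0$ is inessential, then $Y_0$ is acyclic.
\item[$(ii)$] If $E=C$, $n\geq2d+1$, $T$ is a closed hemisphere and $Y_u\neq M$ for all $u$, then $n=2d+1$ and $Y_0=\emptyset$.
\item[$(iii)$] If $E=C$, $n=d+2$ and $T$ is disconnected, then $Y_0=\emptyset$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $U=\{(y,u)\in Y\times S\mid u(a(y))<0\}$. This is a bundle of open $(n-1)$-discs over $Y\setminus Y_0$, so
\[H_c^{j+n-1}(U)\cong H^j(Y,Y_0)\qquad\text{for all }j\in\Z.\]
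Now consider the Leray spectral sequence $H^i(S;\mathcal H^q)\Rightarrow H_c^{i+q}(U)$ of the projection $U\to S$. The stalk of $\mathcal H^q$ at $u$ is $H^q(Y,Y_u)$. By Lemma~\ref{sections}, it is the kernel of $H^q(Y)\to H^q(Y_u)$, so $\mathcal H^q$ is a subsheaf of the constant sheaf $H^q(Y)$. No $Y_u$ is empty, because $Y$ generates $E$. Hence only $\mathcal H^d$ and $\mathcal H^{2d}$ can be non-zero, and $H^i(S;\mathcal H^d)=H^i_c(S\setminus T)$.

$(i)$ Here $\mathcal H^{2d}=0$ and $S\setminus T\cong\R^{n-1}$. So $H^j(Y,Y_0)$ is $\Z_2$ for $j=d$ and zero otherwise. As $Y_0$ is inessential, $H^d(Y,Y_0)\to H^d(Y)$ is an isomorphism. The exact sequence of the pair shows that $Y_0$ is acyclic.

$(ii)$ Here $\mathcal H^{2d}$ is the constant sheaf $\Z_2$. The only differential leaving $H^0(S;\mathcal H^{2d})$ has target $H_c^{d+1}(S\setminus T)$, which injects into $H^{d+1}(S)$. Comparison with the spectral sequence of the product $M\times S\to S$ shows that this differential is zero. So $H^{2d-n+1}(M,Y_0)\neq0$. This forces $n=2d+1$ and, $M$ being connected, $Y_0=\emptyset$.

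$(iii)$ Since $T$ is disconnected, $H_c^1(S\setminus T)\neq0$. No differential enters or leaves this term. Hence $H^0(M,Y_0)\cong H_c^{d+1}(U)\neq0$, and $Y_0=\emptyset$.
\end{proof}

\section{The projection from a block}\label{projection}
Fix a block $F$, let $\pi:V\to V/\<F\>$ be the quotient map and put $D=\pi(C)$. Since $F$ is a face, $C\cap\<F\>=F$ and $D$ contains no line. For $y\in D$ we put $C_y=C\cap\pi^{-1}(y)$.

\subsection{The fibres of the projection}
\begin{prop}\label{proj}
We have $N=3d+2$. For each $y\in D$ there is a unique $\xi(y)\in X$ with $C_y=\xi(y)+F$. If $y\in D^\circ$, then $\xi(y)$ is the only point of $X$ in $C_y$.
\end{prop}
\begin{proof}
Suppose first that $y\in D^\circ$; in particular $y\neq0$. Let $f$ be any linear form which is positive on $F\setminus\{0\}$.

\textbf{Claim:} \emph{If $k,k'\in C_y$ and $f(k')<f(k)$, then $N=3d+2$ and $k\notin X$.}\\
Let $a:V\to\R^n$ be surjective with kernel $\R k\oplus(\<F\>\cap\ker f)$, so $n=N-d-1\geq2d+1$. On $\<F\>$ we have $u\circ a=c(u)f$, where $c$ is a non-zero linear function of $u$. If $c(u)\geq0$, then $Y_u$ contains $[\partial F]$. If $c(u)<0$, then $Y_u$ misses $F$. By Lemma~\ref{meet}, $T$ is the hemisphere $\{c\geq0\}$.

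Suppose that $Y_u=M$. Then $c(u)\geq0$ and $0\leq u(a(k'))=c(u)(f(k')-f(k))$, so $c(u)=0$. Thus $u\circ a$ induces a non-zero form on $V/\<F\>$ which is non-negative on $D$ and vanishes at the interior point $y$. This is absurd, so Lemma~\ref{radon}$(ii)$ applies and proves the claim.

Such pairs $k,k'$ exist since $C_y+F=C_y$, whence $N=3d+2$. The closed convex set $C_y$ has recession cone $F$, so $f$ attains its minimum on it, say at $x$. Then $\Phi(x)\cap F=0$, for otherwise we could subtract a non-zero vector of $F$ from $x$. So $\Phi(x)$ is inessential, and $x\in X$. By the claim, any $x\in X\cap C_y$ minimises \emph{every} form that is positive on $F\setminus\{0\}$. This means that $C_y=x+F$. As $F$ is pointed, $x$ is unique.

Finally, let $y\in D$ be arbitrary and take $k_0\in C^\circ$. For $\varepsilon>0$, put $x_\varepsilon=\xi(y+\varepsilon\pi(k_0))$. Then $k+\varepsilon k_0-x_\varepsilon\in F$ for all $k\in C_y$. So the $x_\varepsilon$ stay bounded as $\varepsilon\to0$, and any limit point $x$ satisfies $x\in X$ and $C_y=x+F$.
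\end{proof}

\textbf{Notation.} For $k\in C$ we put $s(k)=s_F(k)=k-\xi(\pi(k))\in F$. This vector is characterised by
\begin{equation}\label{short}
k-z\in C\iff s(k)-z\in F\qquad(z\in\<F\>).
\end{equation}
Both $s(k)$ and $k-s(k)$ lie in $\Phi(k)$. The map $s$ is positively homogeneous, and for $k,k'\in C$ and $z\in F$ we have
\begin{equation}\label{concave}
s(k+z)=s(k)+z,\qquad s(k+k')-s(k)-s(k')\in F.
\end{equation}
So $f\circ\xi$ is a convex function whenever $f\geq0$ on $F$. Convex functions are continuous on the relative interior of their domain. Hence, \emph{for every face $E\supseteq F$, the restriction of $s$ to $E$ is continuous at each point of $E$ lying over $\pi(E)^\circ$}.

\begin{cor}\label{modular}
Let $Q$ be a face.
\begin{itemize}
\item[$(i)$] $\<Q\>\cap\<F\>=\<Q\cap F\>$. If $Q\cap F$ is a facet of $Q$, then $Q$ is the direct sum of $Q\cap F$ and a ray.
\item[$(ii)$] $(Q\vee A)\cap F=A$ for every face $A$ with $Q\cap F\subseteq A\subseteq F$.
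\item[$(iii)$] If $x$ is extreme and $G$ is a block with $x\in G\subseteq x\vee F$, then $G=x\vee(F\cap G)$.
\item[$(iv)$] Every extreme ray of $F$ is the intersection of $F$ with another block.
\end{itemize}
\end{cor}
\begin{proof}
$(i)$ If $z=k-k'\in\<F\>$ with $k,k'\in Q$, then $z=s(k)-s(k')\in\<Q\cap F\>$. If $Q\cap F$ is a facet of $Q$, then $\pi(Q)$ is a ray $\R_+y$, and $Q=\R_+\xi(y)\oplus(Q\cap F)$.

$(ii)$ Take $k\in Q^\circ$ and $z\in A^\circ$. If $w\in(Q\vee A)\cap F$, then $k+z-\varepsilon w\in C$ for some $\varepsilon>0$. So $s(k)+z-\varepsilon w\in F$. As $s(k)+z\in A$, we get $w\in A$.

$(iii)$ Apply $(ii)$ to the block $G$, with $Q=F$ and $A=x\vee(F\cap G)$.

$(iv)$ Let $p\in F$ be extreme and let $x=\xi(y)$ with $y\in D^\circ$. Then $x+p\notin X$, so $x\vee p$ is essential. Since $s(x)=0$, we have $\Phi(x)\cap F=0$, so $x\vee p$ meets $F$ in $\R_+p$ by $(ii)$. By Lemma~\ref{meet}, so does any block in $x\vee p$.
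\end{proof}

\subsection{Connecting the manifold and the faces}
\begin{prop}\label{union}
A vector $k\in C$ lies in $X$ if and only if $\Phi(k)$ is inessential.
\end{prop}
\begin{proof}
By Lemma~\ref{blocks}, it suffices to show that $k\notin X$ if $\Phi(k)$ contains a block, which we may take to be $F$.

The coordinates of $s$ with respect to a basis of $\<F\>^*$ chosen in $F^*$ are concave. So $s$ is differentiable at some $k_0\in C^\circ$. Let $\theta:V\to\<F\>$ be its derivative there. By \eqref{concave}, $\theta$ is the identity on $\<F\>$ and maps $C$ into $F$. By homogeneity $\theta(k_0)=s(k_0)$, so $\theta$ vanishes on $x_0=\xi(\pi(k_0))$. For each extreme $p\in F$, the face
\[E_p=C\cap\theta^{-1}(\R_+p)\]
contains $x_0+p\notin X$, and is therefore essential. Since $F\subseteq\Phi(k)$, the vector $w=\theta(k)$ lies in $F^\circ$.

Let $W=C\cap\ker\theta$ if $k\in F$, and $W=(C\cap\ker\theta)+\R_+k$ otherwise. This closed pointed cone meets $\<F\>$ only in $0$. So some linear form $g'$ vanishes on $F$ and is positive on $W\setminus\{0\}$. Choose $f_1\in(F^*)^\circ$ with $f_1(w)=1$. For small $\varepsilon>0$, the form
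\[g=\frac{f_1\circ\theta+\varepsilon g'}{1+\varepsilon g'(k)}\]
is positive on $C\setminus\{0\}$. Also, $g(k)=1$ and $g\leq f_1$ on $F$.

Define $a:V\to\<F\>$ by $a(v)=\theta(v)-g(v)w$. Then $a(k)=0$, and $u\circ a=u\circ\theta-u(w)g$ for $u\in\<F\>^*$. We examine the set $T$ of Lemma~\ref{radon}, for $E=C$.
\begin{itemize}
\item If $u$ is a positive multiple of $f_1$, then $u\circ a\geq0$ on $F$. So $u\in T$.
\item If $u(w)=0$, then $u(p)\geq0$ for some extreme $p\in F$, and $u\circ a\geq0$ on $E_p$. So $u\in T$. Note that $u\notin F^*$.
\item If $u\in\partial F^*$, then $u(w)>0$ and $u(p)=0$ for some extreme $p\in F$. So $u\circ a<0$ on $E_p\setminus\{0\}$, and $u\notin T$ by Lemma~\ref{meet}.
\end{itemize}
Hence $T$ is disconnected, and Lemma~\ref{radon}$(iii)$ gives $k\notin X$.
\end{proof}

\begin{lemma}\label{O}
Let $x\notin F$ be extreme with $x\vee F\neq C$, and put $O=\{z\in\partial F\mid x+z\notin X\}$. Then $O\neq\emptyset$, and $H_c^j(O)=0$ for $j\neq d+1$.
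\end{lemma}
\begin{proof}
By Proposition~\ref{union}, $O$ is an open subset of $\partial F\setminus\{0\}$ which is invariant under positive scalars, and $x+F^\circ$ misses $X$. As $[\partial F]$ is a $d$-sphere, it suffices to show that $L=[\partial F]\setminus O$ is acyclic.

Put $E=x\vee F$. Let $f$ be positive on $F\setminus\{0\}$, and take $z_0\in F^\circ$ with $f(z_0)=1$. Choose $a:V\to\R^n$ such that its restriction to $\<E\>$ is surjective with kernel $\R(x+z_0)\oplus(\<F\>\cap\ker f)$. Here $n=\dim E-d-2\geq1$. As in the proof of Proposition~\ref{proj}, $T$ is a closed hemisphere. The set $Y_0$ misses $F$, so it is inessential, and hence acyclic by Lemma~\ref{radon}$(i)$. Since $x$ is extreme, $C_{\pi(x)}=x+F$. So each ray of $E\cap\ker a$ contains exactly one vector $x+z$ with $z\in F$ and $f(z)=1$. This identifies $Y_0$ with $L$.
\end{proof}

\section{The exchange property}\label{exchange}
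\subsection{Direct summands}
\begin{lemma}\label{split}
Let $P\subseteq E$ be faces. Suppose that each extreme vector of $E\setminus P$ lies in a block which has $P$ as a summand. Then $P$ is a summand of $E$.
\end{lemma}
\begin{proof}
We may assume $P\neq E$. For a block $H=P\oplus H'$, let $s_P(k)$ be the $P$-component of $s_H(k)$. By \eqref{short}, for $z\in\<P\>$ we have $k-z\in C$ if and only if $s_P(k)-z\in P$. So $s_P$ does not depend on $H$. If $x\in E\setminus P$ is extreme, we can choose $H$ with $x\in H'$, and \eqref{concave} gives $s_P(k+x)=s_P(k)$. Hence $s_P$ vanishes on the convex cone $R$ generated by these vectors $x$. If $k,k'\in R$ and $k-k'\in\<P\>$, then $k-k'=s_P(k)-s_P(k')=0$. So $E=P\oplus R$.
\end{proof}

\begin{lemma}\label{all}
Let $P$ be an indecomposable summand of a face $E$, with $\dim P>1$. If $P$ lies in one block of $E$, then it lies in all of them.
\end{lemma}
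\begin{proof}
Let $E=P\oplus R$ be a counterexample of least dimension, containing blocks $F\supseteq P$ and $G\not\supseteq P$. Put
\[R_1=\{r\in R\mid p+r\notin X\text{ for some }p\in\partial P\}.\]
This set is open in $R$. By Proposition~\ref{union}, $r\in R_1$ if and only if $P\oplus\Phi(r)$ contains a block which does not contain $P$. Let $\Omega=\partial E\setminus X$, and let $\Omega_1$ consist of the vectors of $\Omega$ whose $R$-component is in $R_1$. Then $\Omega_1$ is open in $\Omega$, contains $G^\circ$ and misses $F^\circ\subseteq\Omega$.

We claim that $\Omega_1$ is closed in $\Omega$. Suppose that $p_n+r_n\in\Omega_1$ tends to $p+r\in\Omega\setminus\Omega_1$. Then $p\in P^\circ$, so $r_n\in\partial R$ for large $n$. Choose $p_n'\in\partial P$ with $p_n'+r_n\notin X$, and unit forms $f_n\in P^*$ and $g_n\in R^*$ vanishing at $p'_n$ and $r_n$, respectively. We may assume $f_n\to f$ and $g_n\to g$. Put $R'=R\cap\ker g$. By Lemma~\ref{meet}, the face $(P\cap\ker f)\oplus R'$ is essential. So $P\oplus R'$ contains a block not containing $P$. It also contains the essential face $P\oplus\Phi(r)$, whose blocks do contain $P$. Since $R'\neq R$, this contradicts the choice of $E$ and proves the claim.

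So $[\partial E]\setminus M$ is disconnected. As $M\cap E\subseteq[\partial E]$, Alexander duality in this sphere gives $H^{\dim E-3}(M\cap E)\neq0$. By Lemma~\ref{sections}, and since $\dim C-3=3d$, we obtain $\dim E=d+3$. Then $\<F\>\cap\<G\>$ has dimension $d+1$. By Corollary~\ref{modular}$(i)$, $F\cap G$ is a facet of $F$, and $F$ is the direct sum of $F\cap G$ and a ray. Being indecomposable and not a ray, $P$ lies in $F\cap G$, a contradiction.
\end{proof}

\begin{defi}
Let $F$ be a block and let $x\notin F$ be extreme. We call the pair $(F,x)$ \emph{exchangeable} if there is a block $\R_+x\oplus A$ with $A$ a facet of $F$. An essential face $E$ is \emph{tame} if all pairs $(F,x)$ contained in $E$ are exchangeable.
\end{defi}

If $(F,x)$ is exchangeable, then Corollary~\ref{modular}$(i)$, applied to the new block, shows that $F$ is the direct sum of $A$ and a ray. So every indecomposable summand of $F$ other than a ray is also a summand of the new block. Together with Lemmas~\ref{split} and~\ref{all}, this gives the following.

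\begin{cor}\label{tame}
Let $E$ be a tame face.
\begin{itemize}
\item[$(i)$] Every extreme vector of $E$ lies in a block of $E$.
\item[$(ii)$] If $P$ is an indecomposable summand of a block of $E$ and $\dim P>1$, then $P$ is a summand of $E$ and lies in every block of $E$.
\item[$(iii)$] If $E$ contains an indecomposable block, then $E$ is that block.\qed
\end{itemize}
\end{cor}

\subsection{Proper faces are tame}
\begin{prop}\label{key}
Let $F$ be a block and let $x\notin F$ be extreme. If $x\vee F\neq C$, then $(F,x)$ is exchangeable. In particular, every proper essential face is tame.
\end{prop}
\begin{proof}
Take a counterexample for which $E=x\vee F$ has least dimension. Then all essential faces strictly contained in $E$ are tame. Let $O$ be as in Lemma~\ref{O}. We will find a non-zero class in $H^m_c(O)$ for some $m\leq d$, contradicting that lemma.

Fix $z_0\in F^\circ$, so that $x+z_0\in E^\circ$. For $h\in E^*$ put $E_h=E\cap\ker h$, and let
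\[Z=\{h\in E^*\mid h(x)=0,\ h(z_0)=1,\ E_h\text{ is essential}\}.\]
By Lemma~\ref{meet}, $Z$ is compact. For $h\in Z$ put $\Omega_h=E_h\setminus X$ and $O_h=O\cap E_h$.

\textbf{Part 1:} \emph{For each $h\in Z$, the group $H^*_c(O_h)$ is $\Z_2$, concentrated in a degree $m(h)\leq d$.}\\
The face $E_h$ is tame, so it contains a block $G$ through $x$. By Corollary~\ref{modular}$(iii)$, $G=x\vee(F\cap G)$. Let $P$ be the indecomposable summand of $G$ containing $x$. If $P$ were a ray, then $G=\R_+x\oplus(F\cap G)$, and $(F,x)$ would be exchangeable. So $\dim P>1$. By Corollary~\ref{tame}, $E_h=P\oplus R$ for some face $R$, and every block of $E_h$ contains $P$.

In particular, each block $G'$ of $E_h$ contains $x$, and so equals $x\vee(F\cap G')$. These blocks cover the extreme vectors of $E_h$, whence $E_h=x\vee(F\cap E_h)$. Writing $P_0=P\cap F$, we conclude that
\[P=x\vee P_0,\qquad F\cap E_h=P_0\oplus R.\]
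Here $P_0\neq0$. As $P$ is indecomposable, Corollary~\ref{modular}$(i)$ gives $\dim P-\dim P_0\geq2$.

Let $R_h$ be the set of $r\in R$ for which $P\oplus\Phi(r)$ is essential. For $p\in P_0$, Corollary~\ref{modular}$(ii)$ shows that $x\vee p=P$ if and only if $p\in P_0^\circ$. So Proposition~\ref{union} yields
\begin{equation}\label{product}
\Omega_h=P^\circ\times R_h,\qquad O_h=P_0^\circ\times R_h.
\end{equation}
By Lemma~\ref{sections}, $H_c^{j+1}(\Omega_h)\cong H^j([E_h],M\cap E_h)$ is $\Z_2$ for $j=d+1$ and zero otherwise. The assertion follows from the K\"unneth formula, with $m(h)=d+2-\dim P+\dim P_0$.

\textbf{Part 2:} \emph{Let $A\subseteq E_h$ be a closed convex cone of dimension $d+2$ such that $[\partial A]$ is an essential subset of $M$. Put $B=A\cap F$. Then $\dim B=m(h)$, $O_h\cap A=B^\circ$, and the restriction $H_c^{m(h)}(O_h)\to H_c^{m(h)}(B^\circ)$ is non-zero.}\\
The generator of $H_c^{d+2}(\Omega_h)$ corresponds to the coboundary of $\alpha$. As $\alpha$ does not vanish on $M\cap A$, the restriction
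\begin{equation}\label{res}
H_c^{d+2}(\Omega_h)\to H_c^{d+2}(\Omega_h\cap A)
\end{equation}
is non-zero. In particular, $A$ meets $\Omega_h$. By Proposition~\ref{union} we have $\Omega_h+E_h\subseteq\Omega_h$. So $\Omega_h$ is convex and $\Omega_h\cap A=A^\circ$. This set is open and closed in the convex set $\Omega_h\cap\<A\>$, and hence equal to it.

Suppose that $\<P\>\not\subseteq\<A\>$. Then some linear form $u$ vanishes on $A$ and is negative somewhere on $P$. The map \eqref{res} factors through $H_c^{d+2}(\Omega_h\cap\{u\geq0\})$. The fibres of $\Omega_h\cap\{u\geq0\}\to R_h$ are the sets $P^\circ\cap\{u\geq-u(r)\}$. Since $u$ is unbounded below on $P^\circ$, each of these is empty or homeomorphic to a closed half-space, and so has trivial compactly supported cohomology. Hence \eqref{res} is zero, a contradiction.

So $\<A\>=\<P\>\oplus W$ for a subspace $W\subseteq\<R\>$, and $A^\circ=P^\circ\times(W\cap R_h)$. Thus $A=P\oplus A'$ for a closed convex cone $A'\subseteq R$ with $(A')^\circ=W\cap R_h$, and $B=P_0\oplus A'$. The first two assertions follow from \eqref{product}. The third follows since, up to a shift in degree, both restrictions coincide with $H_c^*(R_h)\to H_c^*(W\cap R_h)$.

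\textbf{Part 3:} \emph{Let $m$ be the least value of $m(h)$. Then $H_c^m(O)\neq0$.}\\
Put $\Gamma=\{(z,h)\in O\times Z\mid h(z)=0\}$. For $z\in O$, the face $x\vee z$ is essential, and differs from $E$ by Corollary~\ref{modular}$(ii)$. So the proper map $\Gamma\to O$ has non-empty convex fibres. Therefore $Z\neq\emptyset$ and $H^*_c(\Gamma)\cong H^*_c(O)$. The fibres of $q:\Gamma\to Z$ are the sets $O_h$. By Part 1 and the Leray spectral sequence,
\[H_c^m(O)\cong H^0(Z;\mathcal H),\qquad\mathcal H=R^mq_!\,\Z_2.\]
The stalk of $\mathcal H$ at $h$ is $\Z_2$ if $m(h)=m$, and zero otherwise. Let $\gamma(h)$ be its non-zero element in the first case, and zero in the second. We show that $\gamma$ is a continuous section. For this it suffices to prove the following: if $h_n\to h$ and $m(h_n)=m$, then $m(h)=m$, and a local section through $\gamma(h)$ is non-zero at infinitely many $h_n$.

Choose blocks $G_n\subseteq E_{h_n}$ and put $B_n=G_n\cap F$. By Part 2, $\dim B_n=m$. Passing to a subsequence, $[G_n]\to[A]$ and $[B_n]\to[B]$ for closed convex cones $A\subseteq E_h$ and $B\subseteq A\cap F$. If $\dim A<d+2$, then the convex set $[A]$ would be the limit of the essential sets $[\partial G_n]$, contrary to Lemma~\ref{meet}. So $\dim A=d+2$, and $[\partial A]=\lim[\partial G_n]$ is an essential subset of $M$.

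We claim that $B=A\cap F$. Every $G_n$ contains $x$, so $x\in A$. Let $z\in A\cap F$, and write $x+z=\lim k_n$ with $k_n\in G_n$. Since $\pi(x+z)=\pi(x+z_0)\in\pi(E)^\circ$, the restriction of $s$ to $E$ is continuous at $x+z$. So $z=s(x+z)=\lim s(k_n)$. As $s(k_n)\in B_n$, the claim follows. Now Part 2 gives $m(h)=\dim B\leq m$, and hence $m(h)=m$.

Put $L=[\partial F]\setminus O$, and identify $H_c^m(O_h)$ with $H^{m-1}([F\cap E_h],L\cap E_h)$. By continuity, $\gamma(h)$ extends to a class $\widetilde\gamma\in H^{m-1}(U,U\cap U')$, where $U$ and $U'$ are compact neighbourhoods in $[F]$ of $[F\cap E_h]$ and $L$, respectively. Restricting $\widetilde\gamma$ defines a local section of $\mathcal H$ through $\gamma(h)$. By Part 2, $\widetilde\gamma$ is non-zero on $([B],[\partial B])$. The convex sets $[B_n]$ converge to $[B]$ and have the same dimension. So there are homeomorphisms $[B]\to[B_n]$ converging uniformly to the inclusion of $[B]$. For large $n$ they are homotopic to it as maps of $([B],[\partial B])$ into $(U,U\cap U')$. Hence $\widetilde\gamma$ is non-zero on $([B_n],[\partial B_n])$, and the local section is non-zero at $h_n$.

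So $\gamma$ is a non-zero global section of $\mathcal H$. This proves Part 3 and the proposition.
\end{proof}

\section{The polyhedral case and the Veronese case}\label{cases}
We distinguish whether or not $C$ is generated by a block and an extreme vector.

\subsection{The case that $x\vee F\neq C$ for all blocks $F$ and extreme vectors $x$}
\begin{prop}\label{simplex}
In this case, Main Result~\ref{main}$(ii)$ holds.
\end{prop}
\begin{proof}
By Proposition~\ref{key}, $C$ itself is tame. Suppose that a block $F$ has an indecomposable summand of dimension greater than $1$. By Corollary~\ref{tame}$(ii)$, it lies in every block, whereas some block meets $F$ in a ray by Corollary~\ref{modular}$(iv)$. So every block is a direct sum of rays.

We claim that any two extreme vectors $w,x$ lie in a common block. Take a block $F$ through $w$. We may assume $x\notin F$, so there is a block $H=\R_+x\oplus A$ with $A$ a facet of $F$. If $w\in A$, we are done. Otherwise, take a block $G$ with $G\cap F=\R_+w$. Then $G\cap H$ is a non-zero face of $H$ meeting $A$ only in $0$. So $x\in G$, which proves the claim.

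By Lemma~\ref{split}, every extreme ray is a summand of $C$. Hence $[C]$ is a simplex. By Proposition~\ref{union}, $M$ is a union of its faces, and it contains all vertices.
\end{proof}

\subsection{The case that $x\vee F=C$ for some block $F$ and extreme vector $x$}
We call a block \emph{strictly convex} if all its other non-zero faces are rays.

\begin{lemma}\label{strict}
Let $F$ be a block and let $x$ be extreme with $x\vee F=C$. Then $x\vee p$ is a block for each extreme $p\in F$. Moreover, $F$ is strictly convex and is a maximal proper face.
\end{lemma}
\begin{proof}
We have $\pi(x)\in D^\circ$ and $x=\xi(\pi(x))$. By Proposition~\ref{proj}, $x+p\notin X$, so $x\vee p$ is essential. It meets $F$ in $\R_+p$, so it is proper, and hence tame. A block of $x\vee p$ through $x$ equals $x\vee p$ by Corollary~\ref{modular}$(iii)$.

This block is indecomposable. Otherwise $x$ and $p$ would lie in complementary summands, and $x\vee p$ would have dimension $2<d+2$. By Corollary~\ref{tame}$(iii)$, it is a maximal proper face. If $A\neq F$ is a face of $F$ containing $p$, then $x\vee A$ meets $F$ in $A$, so it is a proper face containing $x\vee p$. Hence $A=\R_+p$, and $F$ is strictly convex. Since $\dim F\geq3$, it follows that $F$ is indecomposable, and therefore maximal.
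\end{proof}

\begin{lemma}\label{plane}
All blocks are strictly convex maximal proper faces, and any two distinct extreme rays generate a block. The set $X$ is the union of the extreme rays.
\end{lemma}
\begin{proof}
Let $F$ be as in Lemma~\ref{strict} and let $G$ be another block. Then $F\cap G$ is a ray. For an extreme $q\in F\setminus G$, the face $q\vee G$ strictly contains $F$, and so equals $C$. Thus Lemma~\ref{strict} applies to $G$ as well. By maximality, it now applies to every block and every extreme vector outside it. So each extreme ray lies in a block, and any two generate one. Consequently the non-zero inessential faces are the extreme rays, and Proposition~\ref{union} gives the last assertion.
\end{proof}

We now regard $M$ as a point set of $\PG(3d+2,\R)$. For each block $G$, the $(d+1)$-space $\<G\>$ meets $M$ in $[\partial G]$. By Lemma~\ref{plane} and Corollary~\ref{modular}$(i)$, these spaces satisfy (MM1) and (MM2$^*$). It remains to exclude that $[G]$ has corners.

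\begin{lemma}\label{ovoid}
For each block $G$, the set $[\partial G]$ is an ovoid of $\<G\>$.
\end{lemma}
\begin{proof}
By strict convexity, no three of its points are collinear. Let $p\in[\partial G]$. Choose a block $F$ meeting $G$ in the point $p$, and let $\rho$ be the projection from $\<F\>$ onto $\PG(2d,\R)$. Every point of $M\setminus F$ generates $C$ together with $F$, and so lies over $D^\circ$. By Proposition~\ref{proj}, $\rho$ is injective on $M\setminus F$ and its image is open.

For a block $H\neq F$, the image $\Lambda_H=\rho(\<H\>)$ is a $d$-space. Its points are the lines of $\<H\>$ through the point $H\cap F$, and the secant lines form the open subset $\rho([\partial H]\setminus F)$. If $H\neq G$ and these two blocks meet in a point $q\neq p$, then
\begin{equation}\label{point}
\Lambda_H\cap\Lambda_G=\{\rho(q)\}.
\end{equation}
Indeed, a common line through $\rho(q)$ would contain further points of both open subsets, so that $H$ and $G$ would share more than one point.

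Take $x\in M\setminus(F\cup G)$ and put $G'=x\vee p$. Applying \eqref{point} to $x\vee q$, for any $q\in[\partial G]\setminus\{p\}$, we see that $\rho(x)\notin\Lambda_G$. So $\Lambda_G\cap\Lambda_{G'}$ is a proper subspace of $\Lambda_G$.

Let $y\in\Lambda_G$ represent a line meeting $[\partial G]$ only in $p$. The line joining $\rho(x)$ and $y$ contains a point $\rho(x')$ with $x'\in M\setminus F$ and $x'\neq x$. Then $y\in\Lambda_H$, where $H=x\vee x'$. By \eqref{point}, $H$ can only meet $G$ in $p$. So $H=G'$ and $y\in\Lambda_G\cap\Lambda_{G'}$.

Thus the lines meeting $[\partial G]$ only in $p$ lie in a hyperplane of $\<G\>$. They include all lines through $p$ in a supporting hyperplane of $[G]$ at $p$, so they fill exactly that hyperplane.
\end{proof}

Fact~\ref{DVM} now shows that Main Result~\ref{main}$(i)$ holds. Together with Propositions~\ref{proj} and~\ref{simplex}, this completes the proof of Main Result~\ref{main}.

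\subsection{The corollaries}
A simplex has only finitely many subcomplexes, and there are infinitely many homeomorphism types of manifolds like projective planes in each of the dimensions $8$ and $16$, see \cite{Kr}. This proves Corollary~\ref{finite}.

In case $(ii)$ of the main result, each vertex of $M$ lies in two distinct $2d$-simplices, and hence on at least $2d+1$ edges of $M$. These edges have linearly independent directions. So $M$ contains line segments and has no tangent $2d$-space at its vertices. This proves Corollary~\ref{C1}.

\end{document}
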